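\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xspace,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\enc}{\mathrm{enc}}
\newcommand{\F}{\mathbb{F}}

\title{The Round Complexity of Constant-Factor Dominating Set Approximation on Graphs and Their Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many \CONGEST rounds are needed to approximate a \emph{minimum dominating set (MDS)} within a constant factor, both on the communication network $G$ and on its powers $G^s$. We find the exact exponent of $n$ for every non-integer ratio. It is a step function that drops at each integer. For every integer $r\ge1$ and every ratio $\alpha$ with $r<\alpha<r+1$, we prove the following.
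\begin{enumerate}
\item On $G$, the randomized round complexity of $\alpha$-approximation is $n^{1+1/(2^r-1)\pm o(1)}$.
\item On $G^2$, and on every fixed higher power, it is $n^{1+1/r\pm o(1)}$.
\end{enumerate}
In particular, both problems need a near-quadratic number of rounds below ratio $2$ and become subquadratic above it. For each non-integer ratio above $2$, the problem on $G^2$ is polynomially harder than the problem on $G$. The lower bounds are unconditional and hold on unweighted networks of constant diameter. We also obtain a $(\log\log n+O(1))$-approximation on $G$ in $\tilde O(n)$ rounds.

Earlier near-quadratic lower bounds covered exact MDS on $G$ and ratios below $9/8$ on $G^2$. To our knowledge, no subquadratic constant-factor algorithm was known for either problem.
\end{abstract}

\section{Introduction}\label{sec:intro}

A network $G$ can compute an $O(\log n)$-approximation of its minimum dominating set in polylogarithmically many rounds, using short messages~\cite{JRS02}. With unbounded messages, that is, in the \LOCAL model, it can compute a $(1+\eps)$-approximation in polylogarithmic time~\cite{GKM17}. NP-hardness is no obstacle here, because local computation is free. In the \CONGEST model, where messages have $O(\log n)$ bits, an exact solution needs $\tilde\Omega(n^2)$ rounds~\cite{BCD19}. This is about the time it takes to collect the whole graph at one vertex. Bachrach et al.~\cite{BCD19} asked what happens between these extremes: how efficiently can a network with limited bandwidth beat the ratios achievable in sequential polynomial time?

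Bar-Yehuda, Censor-Hillel, Maus, Pai and Pemmaraju~\cite{BCM20} considered this question for the square $G^2$, with communication still taking place on $G$. They showed that some constant ratios for MDS on $G^2$ need $\tilde\Omega(n^2)$ rounds. They also pointed out that no comparable bound was known on $G$, where nothing faster than $O(n^2)$ rounds was known for any sublogarithmic ratio. It thus remained open whether all constant ratios are quadratically hard, and whether the extra congestion on $G^2$ really makes the problem harder. We answer both questions by giving matching upper and lower bounds for the two problems.

Throughout, $G^s$ is the graph in which two vertices are adjacent if their distance in $G$ is at most $s$. Following~\cite{BCM20}, we write $G^s$-MDS for the task of finding a minimum dominating set of $G^s$ on the network $G$.

\subsection{Our contributions}

Let $R_s(\alpha,n)$ be the least number of rounds in which a randomized \CONGEST algorithm can find an $\alpha$-approximation for $G^s$-MDS, with probability at least $2/3$, on every connected $n$-vertex network.

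\begin{theorem}\label{thm:main}
Let $r\ge1$ be an integer and let $\alpha\in(r,r+1)$ be a constant. Then
\[
R_1(\alpha,n)=n^{1+\frac1{2^r-1}\pm o(1)}
\qquad\text{and}\qquad
R_s(\alpha,n)=n^{1+\frac1r\pm o(1)}\quad\text{for every fixed }s\ge2 .
\]
\end{theorem}

Up to factors $n^{o(1)}$, the first few steps are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|cccc}
 & $1<\alpha<2$ & $2<\alpha<3$ & $3<\alpha<4$ & $4<\alpha<5$\\\hline
$G$-MDS & $n^2$ & $n^{4/3}$ & $n^{8/7}$ & $n^{16/15}$\\
$G^2$-MDS & $n^2$ & $n^{3/2}$ & $n^{4/3}$ & $n^{5/4}$
\end{tabular}
\end{center}
Theorem~\ref{thm:main} is the combination of the following results.

\begin{enumerate}
\item An $(r+\eps)$-approximation for $G$-MDS in $\tilde O(n^{1+1/(2^r-1)})$ rounds (Theorem~\ref{thm:ubG}). With a growing $r$, the same algorithm has ratio $\log\log n+O(1)$ and takes $\tilde O(n)$ rounds.

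The previous bound for these ratios was $O(n^2)$.

\item A lower bound of $n^{1+1/(2^r-1)-o(1)}$ rounds for $G$-MDS at every ratio below $r+1$ (Theorem~\ref{thm:lbG}).

The case $r=1$ extends the near-quadratic hardness of~\cite{BCD19} from exact solutions to all ratios below $2$. The other cases lie beyond the usual two-party framework, which cannot give hardness above ratio $2$ on $G$~\cite{BCD19}.

\item A lower bound of $n^{1+1/r-o(1)}$ rounds for $G^s$-MDS, $s\ge2$, at every ratio below $r+1$ (Theorem~\ref{thm:lbP}), and an $(r+\eps)$-approximation in $\tilde O(n^{1+1/r})$ rounds (Theorem~\ref{thm:ubP}).

The near-quadratic bounds of~\cite{BCM20} apply below ratio $9/8$, or below $7/6$ with weights. In the unweighted case we show that the true threshold is $2$.
\end{enumerate}

Our algorithms use exponential local computation, as the model permits. Superpolynomial computation is necessary for constant ratios unless $\mathrm{NP}\subseteq\mathrm{BPP}$. We do not determine the exponent when $\alpha\ge2$ is exactly an integer; it lies between the values of the two adjacent steps. The lower bounds carry over to weighted MDS, while the algorithms are for the unweighted problem.

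\subsection{Technical Challenges}

Let $\opt$ be the size of an optimal solution, and suppose that we may spend about $n\tau$ rounds. We ignore logarithmic factors in this overview.

\begin{itemize}
\item[(i)] Suppose that $D\cdot\opt$ vertices are still undominated. By solving a random sample of them at a leader, we can reduce $D$ to $D/\tau$ at the price of $\opt$ vertices. This gives the exponent $1+1/r$. To do better on $G$, we use the fact that an edge along which a vertex dominates is also a communication link. We partition $G$ into clusters that each have bandwidth $B$, so that the boundaries affect only $B\cdot\opt$ vertices. Sampling within the clusters then reduces $D$ to $B+D/(B\tau)$, which is $\sqrt{D/\tau}$ for the best $B$. Hence $r$ stages suffice when $n=\tau^{2^r-1}$. The difficulty is to charge the boundaries to $\opt$, whereas standard decompositions charge them to $n$. We do this by analyzing a multigraph that is defined by an optimal solution and that the algorithm never sees.

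\item[(ii)] A matching lower bound must force a solution to pay almost the full optimum $r+1$ times. We encode \emph{labels} as codewords, and selecting one codeword in each part of the network costs almost the whole optimum. We then build test vertices against which an incomplete codeword is useless, even if it lacks only one symbol. The number of tests determines the size of the cut, so it has to be nearly optimal. We achieve this by hashing the code to a field of constant size.

\item[(iii)] The algorithm for $G$ uses a different bandwidth in each stage, and our hard instance has a bottleneck at each of these scales. We place the players at the leaves of a tree of depth $r$ and put a multi-party disjointness instance at every inner node. At depth $d$, about $n\tau^{2^d}$ bits have to cross a cut of about $\tau^{2^d-1}$ edges. The gap of $r+1$ comes from the inequality $1+2+\dots+2^{d-1}<2^d$, which forces one new label for each depth.
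\end{itemize}

\subsection{Further Related Work}

Deurer et al.~\cite{DKM19} give deterministic \CONGEST algorithms with ratio $(1+\eps)(1+\ln(\Delta+1))$, where $\Delta$ is the maximum degree. Fast constant-factor algorithms are known for sparse classes, such as graphs of bounded arboricity~\cite{DGI22}. The locality lower bounds of Kuhn et al.~\cite{KMW16} apply to all constant ratios but are sublogarithmic. Bachrach et al.~\cite{BCD19} prove near-linear lower bounds for logarithmic ratios for weighted $G^s$-MDS with $s\ge2$, and for weighted $G$-MDS under restrictions on the algorithm. Dufoulon et al.~\cite{DPP24} study the message complexity of approximating MDS.

Reductions from communication complexity to \CONGEST go back to Peleg and Rubinovich~\cite{PR00}. Our framework extends the formulation of Censor-Hillel et al.~\cite{CKP17}. For maximum independent set, codes were used to create gaps in~\cite{BCD19}, and Efron et al.~\cite{EGK20} introduced reductions from multi-party promise disjointness.

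Element sampling and the pruning of large sets come from streaming set cover~\cite{DIMV14,HIMV16}. For $m$ sets on $n$ elements, Assadi~\cite{Ass17} showed that the space needed for ratio $\alpha$ is about $mn^{1/\alpha}$. Our algorithm for powers is a \CONGEST implementation of his algorithm. Our clustering builds on Karger's sampling argument~\cite{Kar99} and on the strong components of Bencz\'ur and Karger~\cite{BK96}. Chandra et al.~\cite{CCD24} use random edge partitions to speed up broadcast in highly connected networks.

\subsection{Outline}
\begin{itemize}
\item Section~\ref{sec:notation} fixes the model and the notation.
\item Section~\ref{sec:alg} gives the algorithms, first for $G^s$ and then for $G$.
\item Section~\ref{sec:lb} gives the lower bounds, in the same order.
\end{itemize}

\section{Problems \& Notation}\label{sec:notation}

The network $G=(V,E)$ is connected and has $n$ vertices. The vertices have distinct $O(\log n)$-bit IDs and know $n$. In each synchronous round, a vertex may send $O(\log n)$ bits over each incident edge.

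Let $N_s[v]$ be the set of vertices within distance $s$ of $v$, including $v$, and let $N_s[S]=\bigcup_{v\in S}N_s[v]$. We drop the index when $s=1$. A set $S$ \emph{dominates} $U$ in $G^s$ if $U\subseteq N_s[S]$. We write $\opt$ for the least size of a set that dominates $V$ in the power under consideration. An \emph{$\alpha$-approximation} is such a set of size at most $\alpha\cdot\opt$. Each vertex must output whether it belongs to the solution.

\paragraph{Notation.} We write $[k]=\{1,\dots,k\}$ and $\log=\log_2$. ``With high probability'' (w.h.p.) means with probability at least $1-n^{-c}$, for any desired constant $c$. By pipelining on a BFS tree, any $x$ messages can be made known to all vertices in $O(n+x)$ rounds. In particular, a vertex set whose members know that they belong to it can be made \emph{public} in $O(n)$ rounds. For a sum $X$ of independent indicator variables, we use the Chernoff bounds
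\[
\Pr[X\ge2\mu]\le e^{-\mu/3}\ \text{ if }\mathbb{E}X\le\mu,
\qquad
\Pr[X\le\mu/2]\le e^{-\mu/8}\ \text{ if }\mathbb{E}X\ge\mu .
\]

\section{Distributed Minimum Dominating Set (Algorithms)}\label{sec:alg}

In this section $r\ge1$ is an integer and $\eps\in(0,1]$. For a sufficiently large constant $c_0$, set
\[
\delta=\frac{\eps}{2r},\qquad L=\left\lceil \frac{c_0\ln n}{\delta}\right\rceil=O\!\left(\frac{r\log n}{\eps}\right).
\]
The algorithms do not need to know $\opt$. Where a running time holds w.h.p., we stop the step at that time bound and count an overrun as a failure.

\subsection{\CONGEST: $(r+\eps)$-Approximation for $G^s$-MDS (Warmup)}

\begin{theorem}\label{thm:ubP}
For $s\ge1$ and $r\le\log n$, there is a \CONGEST algorithm that w.h.p.\ computes an $(r+\eps)$-approximation for $G^s$-MDS in $O(s\,n^{1+1/r}L^3)$ rounds.
\end{theorem}

The algorithm alternates between two steps, both of which we reuse for $G$. The first ensures that no vertex can dominate many of the remaining vertices.

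\begin{lemma}[Pruning]\label{lem:prune}
Given a public set $U\subseteq V$ and a number $h\ge1$, one can deterministically compute, in $O(sn)$ rounds, public sets $P\subseteq V$ and $U'\subseteq U$ such that
\[
|P|\le |U|/h,\qquad U\setminus U'\subseteq N_s[P],\qquad |N_s[v]\cap U'|<h\ \text{ for all }v\in V .
\]
\end{lemma}
\begin{proof}
Every vertex $v$ first learns $N_s[v]$, by exchanging lists with its neighbors $s$ times. This takes $O(sn)$ rounds. Start with $P=\emptyset$ and $U'=U$, and call $v$ \emph{heavy} while $|N_s[v]\cap U'|\ge h$.

In each iteration, a heavy vertex $v$ joins $P$ if it has the largest ID among the heavy vertices within distance $4s$. It deletes $\lceil h\rceil$ vertices of $N_s[v]$ from $U'$ and floods their IDs to distance $2s$. This reaches every vertex whose count changes. The flooded balls are disjoint, so an iteration takes $O(s+h)$ rounds and no vertex is deleted twice. In particular, $|P|\le|U|/h$.

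As long as a heavy vertex exists, each iteration deletes at least $h$ vertices. Hence none exists after $\lfloor n/h\rfloor$ iterations, which take $O(sn)$ rounds in total.
\end{proof}

\begin{lemma}[Sampling]\label{lem:sample}
Fix $U\subseteq V$, and let $Z$ contain each vertex of $U$ independently with probability $\pi$. W.h.p., every set $S$ with $|S|\le2\opt$ and $|Z\setminus N_s[S]|\le2L\cdot\opt$ satisfies $|U\setminus N_s[S]|\le4L\cdot\opt/\pi$.
\end{lemma}
\begin{proof}
Fix $S$ with $|U\setminus N_s[S]|>4L\cdot\opt/\pi$. The mean of $|Z\setminus N_s[S]|$ exceeds $4L\cdot\opt$. So this number is at most $2L\cdot\opt$ with probability at most $e^{-L\cdot\opt/2}$. Take a union bound over the at most $(n+1)^{2\opt}$ sets $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ubP}]
Let $\tau=n^{1/r}$ and $D_i=\tau^{r-i}$, and start with $U=V$. Stage $i=1,\dots,r$ proceeds as follows. Apply Lemma~\ref{lem:prune} with $h=D_{i-1}/\delta$ to obtain $P$ and $U'$. Sample $Z\subseteq U'$ with probability $\pi=\min\{1,4L/D_i\}$ and make $Z$ public. Each vertex $v$ sends $N_s[v]\cap Z$ to a leader, which announces a smallest set $S$ dominating $Z$. Add $P\cup S$ to the solution and replace $U$ by $U'\setminus N_s[S]$.

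\smallskip\noindent\textbf{Correctness:} A vertex leaves $U$ only when it is dominated. In the last stage $\pi=1$, so $U$ becomes empty.

\smallskip\noindent\textbf{Approximation Factor:} In every stage $|S|\le\opt$. By Lemma~\ref{lem:sample}, w.h.p.\ $|U|\le D_i\cdot\opt$ after stage $i$. This also holds initially, as $D_0=n$. Thus $|P|\le\delta\cdot\opt$ in every stage, and the solution has size at most $r(1+\delta)\opt$.

\smallskip\noindent\textbf{Runtime:} Each list has expected length at most $\pi h\le4L\tau/\delta$, and w.h.p.\ at most twice this bound. A stage therefore takes $O(sn+nL\tau/\delta)$ rounds. The theorem follows since $r\le L$ and $1/\delta\le L$.
\end{proof}

\subsection{\CONGEST: $(r+\eps)$-Approximation for $G$-MDS}

We now take $s=1$ and prove the following.

\begin{theorem}\label{thm:ubG}
For $r\le\lceil\log(1+\log n)\rceil$, there is a \CONGEST algorithm that w.h.p.\ computes an $(r+\eps)$-approximation for $G$-MDS in $O(n^{1+1/(2^r-1)}L^4)$ rounds. For the largest such $r$ and $\eps=1$, this is a $(\log\log n+O(1))$-approximation in $\tilde O(n)$ rounds.
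\end{theorem}

\noindent\textbf{Anchors:} We first compute a rough dominating set $A$, which is used only for communication. Start with $U=V$ and apply Lemma~\ref{lem:prune} for $h=2^{\lfloor\log n\rfloor},\dots,4,2,1$, each time replacing $U$ by $U'$. Let $A$ be the union of the resulting sets $P$. Before the call with threshold $h$, every vertex dominates fewer than $2h$ vertices of $U$. So $|U|<2h\cdot\opt$, and the call selects at most $2\opt$ vertices. After the call with $h=1$, the set $U$ is empty. Thus in $O(n\log n)$ rounds we obtain a dominating set $A$ with
\begin{equation}\label{eq:anchors}
|A|+\opt\le(3+2\log n)\,\opt\le L\cdot\opt .
\end{equation}
Every vertex $u$ chooses an \emph{anchor} $a(u)\in A\cap N[u]$. For the analysis, we also fix an optimal dominating set $O$ and a vertex $o(u)\in O\cap N[u]$ for every $u$.

\medskip\noindent\textbf{Clusters:} Let $B$ be an integer with $1\le B\le n^2$. Every vertex picks an independent uniform color in $[B]$. Let $G_i$ be the spanning subgraph of $G$ consisting of the edges that have at least one endpoint of color $i$. Each edge lies in at most two of these graphs. Two vertices belong to the same \emph{cluster} if they are connected in $G_i$ for every $i\in[B]$. The connecting paths may leave the cluster.

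The cluster of $a(u)$ will be responsible for dominating $u$. Call $u$ \emph{split} if $a(u)$ and $o(u)$ lie in different clusters.

\begin{lemma}[Few Split Vertices]\label{lem:split}
W.h.p., at most $BL^2\cdot\opt$ vertices are split.
\end{lemma}
\begin{proof}
Form a multigraph on $A\cup O$ that has an edge $e_u=\{a(u),o(u)\}$ for every $u$ with $a(u)\ne o(u)$. Start with all of $A\cup O$ as one piece. While the subgraph induced by some piece has a cut of fewer than $BL$ edges, divide the piece along that cut. There are fewer than $|A|+\opt$ divisions. By~\eqref{eq:anchors}, at most $BL^2\cdot\opt$ edges end up between different pieces. Each final piece is a single vertex or is $BL$-edge-connected. The pieces do not depend on the colors.

Give $e_u$ the color of $u$, so that the edge colors are independent and uniform. Consider a piece with edge connectivity $\lambda\ge BL$. By Karger's cut-counting theorem~\cite{Kar99}, for every integer $j\ge1$ it has at most $n^{2j}$ cuts with at most $j\lambda$ edges. A cut with at least $j\lambda$ edges misses a given color with probability at most $(1-1/B)^{j\lambda}\le e^{-jL}$. So the edges of that color fail to connect the piece with probability at most $\sum_{j\ge1}n^{2(j+1)}e^{-jL}$. By a union bound, w.h.p.\ every piece is connected in every color.

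If $e_u$ has color $i$, then $G_i$ contains all edges at $u$, and hence connects $a(u)$ to $o(u)$. Every piece therefore lies within one cluster. So $u$ can be split only if $e_u$ joins two different pieces.
\end{proof}

\noindent\textbf{Algorithm for one stage:} The input is a public set $U$, a number $D\ge1$ and the number of colors $B$.
\begin{enumerate}
\item Apply Lemma~\ref{lem:prune} to $U$ with $h=D/\delta$, obtaining $P$ and $U'$.
\item Choose fresh colors. Build a BFS tree in every component of every $G_i$, and determine the clusters. The smallest vertex of each cluster is its \emph{leader}.
\item Sample $Z\subseteq U'$ with probability $\pi=\delta/(2BL)$. Every $u\in Z$ sends $N[u]$ to $a(u)$, which creates a \emph{record} $(a(u),u,v)$ for each $v\in N[u]$.
\item Every anchor divides its records evenly among the $B$ colors. It broadcasts those of color $i$ on its tree in $G_i$.
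\item For a cluster $Q$, let $Z_Q=\{u\in Z: a(u)\in Q\}$. The leader of $Q$ announces a set $S_Q\subseteq V$ that minimizes
\[
f_Q(S)=|S|+\frac{|Z_Q\setminus N[S]|}{L}.
\]
\item Return $P\cup\bigcup_QS_Q$.
\end{enumerate}
The leaders do not know which vertices are split. The second term of $f_Q$ allows them to leave such vertices undominated for a small penalty.

\begin{lemma}[One Stage]\label{lem:stage}
Suppose that $|U|\le D\cdot\opt$. W.h.p., the stage takes $O(n(L+D/B^2))$ rounds and returns at most $(1+2\delta)\opt$ vertices, which dominate all but $BL^3\cdot\opt$ vertices of $U$.
\end{lemma}
\begin{proof}
\textbf{Runtime:} Steps 1 and 3 take $O(n)$ rounds. Since an edge belongs to at most two graphs $G_i$, algorithms on all of them can run in parallel with a slowdown of $2$. Flooding the smallest ID builds all the trees in $O(n)$ rounds.

Two vertices are in the same cluster exactly when their lists of $B$ tree roots agree. Each vertex treats its list as the coefficients of a polynomial and evaluates it at a common random point of a prime field of sufficiently large size $n^{O(1)}$. It broadcasts the value together with its ID. W.h.p.\ different lists give different values, so all vertices know the clusters after $O(n)$ more rounds.

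For every $v$, the mean of $|N[v]\cap Z|$ is at most $\pi h=D/(2BL)$. W.h.p.\ all of these numbers are at most $D/B+2L$. Their sum is the number of records. Each color therefore receives at most $n(D/B+2L)/B+n$ records, where the last term accounts for rounding at the anchors. Pipelining completes Step 4 in $O(n(L+D/B^2))$ rounds.

The leader of $Q$ shares all $B$ trees with every anchor in $Q$. So it learns $N[u]$ for every $u\in Z_Q$, which is all it needs to minimize $f_Q$. The announcements take $O(n)$ rounds, because $\sum_Q|S_Q|\le\sum_Qf_Q(\emptyset)\le n$.

\smallskip\noindent\textbf{Size:} We have $|P|\le|U|/h\le\delta\cdot\opt$. Condition on a coloring that satisfies Lemma~\ref{lem:split}. The expected number of split vertices in $Z$ is then at most $\pi BL^2\cdot\opt=\delta L\cdot\opt/2$. As $\delta L\ge c_0\ln n$, w.h.p.\ there are at most $\delta L\cdot\opt$ of them. Every vertex of $Z_Q$ that is not split is dominated by $O\cap Q$. The clusters are disjoint, so
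\begin{equation}\label{eq:sum}
\sum_Qf_Q(S_Q)\le\sum_Qf_Q(O\cap Q)\le(1+\delta)\opt .
\end{equation}
In particular, $S=\bigcup_QS_Q$ has size at most $(1+\delta)\opt$.

\smallskip\noindent\textbf{Progress:} By~\eqref{eq:sum}, $|S|\le2\opt$ and $|Z\setminus N[S]|\le2L\cdot\opt$. Lemma~\ref{lem:sample} gives
\[
|U'\setminus N[S]|\le\frac{4L\cdot\opt}{\pi}=\frac{8BL^2\cdot\opt}{\delta}\le BL^3\cdot\opt .
\]
The vertices of $U\setminus U'$ are dominated by $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ubG}]
Let $\tau=\lceil n^{1/(2^r-1)}\rceil$. For $0\le i<r$, put $B_i=\tau^{2^{r-i}-1}$ and $D_i=B_iL^3$. Then
\[
B_0\ge n,\qquad B_{i-1}=\tau B_i^2,\qquad B_{r-1}=\tau .
\]
For $i\ge1$, the bound on $r$ gives $B_i\le2^{2^{r-1}-1}\sqrt n\le n^2$.

Compute the anchors and let $U=V$. For $i=1,\dots,r-1$, run a stage with $D=D_{i-1}$ and $B=B_i$. Add the returned vertices to the solution, and remove the vertices they dominate from $U$. By Lemma~\ref{lem:stage} and induction, w.h.p.\ $|U|\le D_i\cdot\opt$ after $i$ stages.

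In a last stage, apply Lemma~\ref{lem:prune} with $h=D_{r-1}/\delta$ and send all lists $N[v]\cap U'$ to one leader. Add $P$ and a smallest set dominating $U'$ to the solution.

\smallskip\noindent\textbf{Correctness:} The last stage dominates all remaining vertices.

\smallskip\noindent\textbf{Approximation Factor:} Each of the $r$ stages adds at most $(1+2\delta)\opt$ vertices, and $r(1+2\delta)=r+\eps$.

\smallskip\noindent\textbf{Runtime:} Since $D_{i-1}/B_i^2=\tau L^3$, each of the first $r-1\le L$ stages takes $O(n\tau L^3)$ rounds. The last stage takes $O(n\tau L^3/\delta)$ rounds. The total is $O(n\tau L^4)$.
\end{proof}

\section{Distributed Minimum Dominating Set (Lower Bounds)}\label{sec:lb}

Section~\ref{sec:framework} sets up a reduction from several communication problems at once. Section~\ref{sec:gadget} constructs the gadget that creates the gap. We apply it to $G^s$ in Section~\ref{sec:lbP} and to $G$ in Section~\ref{sec:lbG}.

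\subsection{Reduction from Communication Complexity: Many Players and Many Cuts}\label{sec:framework}

In \emph{$k$-party promise disjointness}, player $j\in[k]$ holds a subset $X_j$ of a universe of size $K$. In a \emph{no-instance}, the sets are pairwise disjoint. In a \emph{yes-instance}, one element lies in all the sets, and they are otherwise pairwise disjoint. The players communicate on a shared blackboard. For every constant $k\ge2$, a public-coin protocol that distinguishes the two cases with error at most $1/3$ needs $\Omega(K)$ bits~\cite{AMS99,CKS03}.

\begin{definition}[Gap Family]\label{def:family}
Consider a constant number of $k$-party promise disjointness instances, where instance $x$ has universe size $K_x$ and inputs $X_{x,1},\dots,X_{x,k}$. An \emph{$\alpha$-gap family} for $G^s$-MDS assigns to each choice of all the inputs a connected graph on a fixed set $V$ of $n$ vertices. For some numbers $Y$ and $C_x\ge1$, it satisfies the following.
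\begin{enumerate}
\item For every $x$, there is a fixed partition $V=V_{x,1}\cup\dots\cup V_{x,k}$ such that $X_{x,j}$ affects only edges inside $V_{x,j}$. In every graph of the family, at most $C_x$ edges join different parts.
\item If all instances are yes-instances, then $\opt\le Y$.
\item If all instances are no-instances, then $\opt>\alpha Y$.
\end{enumerate}
\end{definition}

The partition may differ from one instance to the next. Nothing is required of $\opt$ when the answers are mixed.

\begin{lemma}\label{lem:framework}
Suppose that an $R$-round \CONGEST algorithm finds an $\alpha$-approximation with probability at least $2/3$ on every graph of an $\alpha$-gap family. Then
\[
R+1=\Omega\left(\min_x\frac{K_x}{C_x\log n}\right).
\]
\end{lemma}
\begin{proof}
Let $\nu$ be the number of instances and let $\gamma=1/(4\nu)$. We first choose hard input distributions. Fix $x$ and a small constant $\beta>0$, and consider the following finite zero-sum game. One side picks a yes-input and a no-input. The other picks a deterministic protocol of cost at most $\beta K_x$. The payoff is the indicator that the protocol accepts the yes-input minus the indicator that it accepts the no-input.

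Suppose that the value of the game exceeds $\gamma$. Then some public-coin protocol of cost $\beta K_x$ accepts every yes-input with probability at least $\gamma$ higher than every no-input. Repeating it $O(1/\gamma^2)$ times and comparing with a threshold solves promise disjointness, which is impossible for small $\beta$. By the minimax theorem, there are therefore distributions $\mathcal Y_x$ on yes-inputs and $\mathcal N_x$ on no-inputs such that every public-coin protocol of cost at most $\beta K_x$ satisfies
\begin{equation}\label{eq:adv}
\Pr_{\mathcal Y_x}[\text{accept}]-\Pr_{\mathcal N_x}[\text{accept}]\le\gamma .
\end{equation}

Say that the distributed algorithm \emph{accepts} if it selects at most $\alpha Y$ vertices. Draw the instances independently. If each $x$ is drawn from $\mathcal Y_x$, the algorithm accepts with probability at least $2/3$. If each is drawn from $\mathcal N_x$, it accepts with probability at most $1/3$. Switch the distributions one at a time. For some $x$, the switch lowers the acceptance probability by at least $1/(3\nu)>\gamma$.

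The players of this instance $x$ now use public coins to draw all other instances from the distributions in force at that switch. Player $j$ then knows all edges incident to $V_{x,j}$ and simulates these vertices. The players write on the blackboard the messages sent between parts, and finally the number of selected vertices in each part. This protocol costs $O((R+1)C_x\log n)$ bits and violates~\eqref{eq:adv}. So its cost exceeds $\beta K_x$.
\end{proof}

\subsection{The Test Gadget}\label{sec:gadget}

Fix positive integer constants $\kappa\le\ell$, $M$ and $w^*$. Then fix a prime field $\F$ of constant size
\[
|\F|>\ell+w^*+(M\kappa)^2+M^\ell+1 .
\]
Let $\Sigma=\F^b$ and $q=|\Sigma|$. Only $b$, and with it $q$, will grow with $n$.

\medskip\noindent\textbf{Labels and banks:} A \emph{label} is a word $J\in\Sigma^\kappa$. Fix distinct points $\xi_1,\dots,\xi_\ell\in\F$. There is a unique polynomial of degree less than $\kappa$, with coefficients in the vector space $\Sigma$, that has value $J_t$ at $\xi_t$ for all $t\le\kappa$. Its values at all $\ell$ points form the \emph{codeword} $\enc(J)\in\Sigma^\ell$. Thus $\enc(J)_t=J_t$ for $t\le\kappa$, and distinct codewords agree in fewer than $\kappa$ positions. Let $\mathcal C\subseteq\F^\ell$ be the Reed--Solomon code obtained in the same way with $\F$ in place of $\Sigma$. Any linear map $\Sigma\to\F$, applied to each position, commutes with the encoding. In particular, it sends codewords into $\mathcal C$.

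A \emph{bank} is a set of $\ell q$ vertices named $(t,\sigma)$, for $t\in[\ell]$ and $\sigma\in\Sigma$. A vertex set $S$ \emph{spells} $J$ in a bank if it contains the $\ell$ vertices $(t,\enc(J)_t)$ of that bank. Two labels share fewer than $\kappa$ of these vertices. So a set that spells $r+1$ labels in a bank contains at least
\begin{equation}\label{eq:cost}
\Lambda=(r+1)\ell-(r+1)^2\kappa
\end{equation}
vertices of the bank.

\medskip\noindent\textbf{Tables:} A \emph{table} $T$ has a \emph{format}, which is a pair of disjoint nonempty sets $I_T,I'_T\subseteq[\kappa]$, and a \emph{content} $X_T\subseteq\Sigma^{I_T}\times\Sigma^{I'_T}$. Its \emph{width} is $|I'_T|$. It has one \emph{row vertex} for each $g\in\Sigma^{I_T}$. A label $J$ \emph{passes} $T$ if $(J|_{I_T},J|_{I'_T})\in X_T$, and \emph{fails} $T$ otherwise. We call $J|_{I_T}$ the \emph{row of $J$}. The contents will be the players' inputs.

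\begin{quote}
\textbf{Challenge 1:} The number of tests should depend on the number of complete codewords that they must defeat. Other selected vertices should contribute almost nothing to it.
\end{quote}

To meet this challenge, a test stores a constant-size hash of the set it defeats. It stores actual symbols only for complete codewords, and only at the positions $I'_T$ of one table per codeword.

\begin{lemma}[Test Gadget]\label{lem:gadget}
Suppose that we are given two banks, which may coincide, a constant number of tables, and an integer \emph{capacity} $w$ with $0\le w\le w^*$. There is a set of $O(q^{w+1})$ \emph{test} vertices, adjacent only to vertices of these banks and rows of these tables, with the following properties.
\begin{enumerate}
\item[(a)] The set of tests does not depend on the contents. The content of a table affects only the edges between the tests and its rows. Every test has a neighbor in a bank.
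\item[(b)] Suppose that $J$ passes all the tables. If $S$ spells $J$ in both banks and contains the row of $J$ in every table, then every test has a neighbor in $S$.
\item[(c)] Let $|S|\le M$. Suppose that each label spelled by $S$ in both banks is assigned a table that it fails. If the widths of the assigned tables, summed over these labels, total at most $w$, then some test has no neighbor in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
We create one test for every choice of the following data.
\begin{itemize}
\item A nonzero linear map $\psi:\Sigma\to\F$.
\item Sets $H^1_t,H^2_t\subseteq\F$ for $t\in[\ell]$. They determine
$W=\{c\in\mathcal C: c_t\in H^1_t\cap H^2_t\text{ for all }t\}$.
\item For each $c\in W$, a table $T(c)$ and a word $y^c\in\Sigma^{I'_{T(c)}}$, subject to $\sum_{c\in W}|I'_{T(c)}|\le w$.
\end{itemize}
There are fewer than $q$ choices of $\psi$, a constant number of choices of the sets and tables, and at most $q^w$ choices of the words. This gives $O(q^{w+1})$ tests. A test is adjacent to the following vertices.
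\begin{enumerate}
\item[(E1)] The vertex $(t,\sigma)$ of bank $i\in\{1,2\}$, if $\psi(\sigma)\notin H^i_t$.
\item[(E2)] The vertex $(t,\sigma)$ of bank $1$, if some $c\in W$ has $t\in I'_{T(c)}$, $\psi(\sigma)=c_t$ and $\sigma\ne y^c_t$.
\item[(E3)] The row $g$ of table $T$, if some $c\in W$ has $T(c)=T$, $\psi(g_t)=c_t$ for all $t\in I_T$, and $(g,y^c)\in X_T$.
\end{enumerate}

\emph{(a)} Only (E3) refers to the contents. Since widths are positive, $|W|\le w<|\mathcal C|$, so some $H^i_t$ is a proper subset of $\F$. As $\psi$ is onto, (E1) provides a neighbor.

\emph{(b)} Fix a test and let $c=\psi(\enc(J))\in\mathcal C$. If $c\notin W$, then (E1) applies to one of the vertices that spell $J$. Otherwise, let $T=T(c)$. If $J_t\ne y^c_t$ for some $t\in I'_T$, then (E2) applies to $(t,J_t)$. In the remaining case $y^c=J|_{I'_T}$. Since $J$ passes $T$, rule (E3) applies to the row of $J$.

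\emph{(c)} Let $S^i_t$ be the set of symbols $\sigma$ for which $S$ contains the vertex $(t,\sigma)$ of bank $i$. We claim that there is a nonzero linear map $\psi$ with two properties.
\begin{enumerate}
\item[(P1)] It is injective on the set of symbols that occur in the names of the bank and row vertices in $S$. There are at most $M\kappa$ such symbols.
\item[(P2)] If $z\in\prod_t(S^1_t\cap S^2_t)$ is not a codeword, then $\psi(z)\notin\mathcal C$. There are at most $M^\ell$ such words.
\end{enumerate}
Each requirement follows if $\psi$ does not vanish on one particular nonzero vector. For (P1), this is the difference of two symbols. For (P2), it is a nonzero entry of $z-\enc(z_1,\dots,z_\kappa)$. One more vector ensures that $\psi\ne0$. A uniformly random linear map vanishes on a given nonzero vector with probability $1/|\F|$, and we have listed fewer than $|\F|$ vectors. This proves the claim.

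Set $H^i_t=\psi(S^i_t)$. By (P1), every $c\in W$ equals $\psi(z)$ for a unique $z\in\prod_t(S^1_t\cap S^2_t)$. By (P2), $z=\enc(J^c)$ for a label $J^c$, and $S$ spells this label in both banks. Distinct $c$ give distinct labels. Let $T(c)$ be the table assigned to $J^c$, and let $y^c=J^c|_{I'_{T(c)}}$. The widths sum to at most $w$, so these data define a test.

No vertex of $S$ satisfies (E1), by the choice of the sets $H^i_t$. If a vertex $(t,\sigma)\in S$ of bank $1$ has $t\in I'_{T(c)}$ and $\psi(\sigma)=c_t$, then (P1) gives $\sigma=J^c_t=y^c_t$. So it does not satisfy (E2). If a row $g\in S$ of $T(c)$ has $\psi(g_t)=c_t$ for all $t\in I_{T(c)}$, then by (P1) it is the row of $J^c$. As $J^c$ fails $T(c)$, we have $(g,y^c)\notin X_{T(c)}$. So it does not satisfy (E3). The test has no neighbor in $S$.
\end{proof}

\subsection{\CONGEST: Lower Bound for $G^s$-MDS (Warmup)}\label{sec:lbP}

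\begin{theorem}\label{thm:lbP}
Fix integers $r\ge1$ and $s\ge2$, a ratio $1\le\alpha<r+1$, and $\eta>0$. Then $R_s(\alpha,n)=\Omega(n^{1+1/r-\eta})$. This holds even on networks of diameter $O(s)$.
\end{theorem}

\noindent\textbf{Parameters:} Let $m$ be a large integer constant and let $k=r+1$. Put $\kappa=m(r+1)$, and partition $[\kappa]$ into a set $I$ of size $mr$ and a set $I'$ of size $m$. We use one disjointness instance $X_1,\dots,X_k$ on the universe $\Sigma^I\times\Sigma^{I'}$. Let $Y=\ell+2k$, with $\ell$ so large that $\Lambda>\alpha Y$; this is possible by~\eqref{eq:cost}. Let $M=\lceil\alpha Y\rceil$ and $w^*=mr$.

\medskip\noindent\textbf{The lower bound graph family:} There is a single bank, owned by player $1$. Player $j$ owns the rows of a table $T_j$ with format $(I,I')$ and content $X_j$. \emph{Gadget $j$} is given by Lemma~\ref{lem:gadget} for this bank (taken twice), the table $T_j$ and capacity $mr$.

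We do not put the gadget's edges into $G$. We realize them as paths of length $s$ that share edges, in the spirit of the shared path gadgets of~\cite{BCM20}. Player $j$ owns $M+1$ disjoint \emph{blocks}, each of which contains the following.
\begin{itemize}
\item A copy of every test of gadget $j$.
\item A \emph{relay} for each bank vertex $v$. It is joined to $v$ by a new path with $s-1$ edges. It is adjacent to those tests of the block that are neighbors of $v$ in the gadget.
\item A \emph{port} for each test $e$ of the block. It is joined to $e$ by a new path with $s-1$ edges. It is adjacent to those rows that are neighbors of $e$ in the gadget.
\end{itemize}
The inner vertices of these paths belong to the block. Finally, player $j$ gets a \emph{hub}, which is joined by a new path with $s$ edges to every non-test vertex that the player owns so far. The player owns these paths too. If such a path ends in a block, then its inner vertices are added to the block. The graph is connected and has diameter $O(s)$.

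\begin{lemma}\label{lem:gapP}
For a yes-instance, $\opt\le Y$. For a no-instance, $\opt>\alpha Y$.
\end{lemma}
\begin{proof}
In a yes-instance, the common element is a label $J$ that passes every table. Select the $\ell$ vertices that spell $J$, the $k$ rows of $J$ and the $k$ hubs. In $G^s$, the hubs dominate all non-test vertices. The tests are dominated by Lemma~\ref{lem:gadget}(b).

For a no-instance, let $|S|\le\alpha Y$. Since $\Lambda>\alpha Y$, the set $S$ spells at most $r$ labels. Each of them passes at most one of the $r+1$ tables, so all of them fail some table $T_j$. Assigning $T_j$ to each label gives total width at most $mr$. By Lemma~\ref{lem:gadget}(c), some test $e$ of gadget $j$ has no gadget neighbor in $S$.

Take the copy of $e$ in a block of player $j$ that is disjoint from $S$. A path can enter this block only from a bank vertex, a row or the hub. From the hub, it needs more than $s$ edges to reach a test. From a bank vertex or a row it needs at least $s$ edges, and with exactly $s$ edges it reaches only tests that are gadget neighbors of that vertex. So no vertex of $S$ is within distance $s$ of this copy of $e$.
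\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lbP}]
The graph has $O(q^{mr+1})$ vertices. Given a large $n$, take the largest $b$ for which it has at most $n$ vertices, so that $q=\Omega(n^{1/(mr+1)})$. Pad the graph to $n$ vertices by attaching pendant vertices to a hub. This does not affect Lemma~\ref{lem:gapP}.

The input $X_j$ affects only edges between ports and rows of player $j$. The only edges between different players join bank vertices to their relay paths, and there are $O(q)$ of them. We thus have an $\alpha$-gap family with $K=q^{m(r+1)}$ and $C=O(q)$. Lemma~\ref{lem:framework} gives
\[
R+1=\Omega\left(n^{\frac{m(r+1)-1}{mr+1}}\Big/\log n\right).
\]
For large $m$, the exponent exceeds $1+1/r-\eta$.
\end{proof}

\subsection{\CONGEST: Lower Bound for $G$-MDS}\label{sec:lbG}

\begin{theorem}\label{thm:lbG}
Fix an integer $r\ge1$, a ratio $1\le\alpha<r+1$, and $\eta>0$. Then $R_1(\alpha,n)=\Omega(n^{1+1/(2^r-1)-\eta})$. This holds even on networks of diameter at most $5$.
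\end{theorem}

\begin{quote}
\textbf{Challenge 2:} On $G$ there are no relays. Every test that is adjacent to another player's bank contributes its own edges to the cut.
\end{quote}

We give every player a bank of its own and arrange the players as the leaves of a tree. Players that are far apart in the tree are linked by gadgets of small capacity, and players that are close by gadgets of large capacity.

\medskip\noindent\textbf{Parameters:} Let $m$ be a large integer constant. Choose $k$ with $(1-r^2/k)(r+1)>\alpha$, and consider the complete $k$-ary tree whose root has depth $0$ and whose leaves have depth $r$. Put
\[
w_d=m(2^d-1)\qquad\text{for }0\le d\le r .
\]
For each inner node $x$, of depth $d$ say, reserve sets of positions $I_x$ and $I'_x$ with $|I_x|=w_r$ and $|I'_x|=m2^d$. All of these sets are disjoint, and together they form $[\kappa]$. Node $x$ carries a disjointness instance $X_{x,1},\dots,X_{x,k}$ on the universe $\Sigma^{I_x}\times\Sigma^{I'_x}$. Let $Y=k^r(\ell+r+1)$. By~\eqref{eq:cost} and the choice of $k$, we can take $\ell$ so large that
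\begin{equation}\label{eq:ell}
(1-r^2/k)\,k^r\Lambda>\alpha Y .
\end{equation}
Let $M=\lceil\alpha Y\rceil$ and $w^*=w_r$.

\medskip\noindent\textbf{The lower bound graph family:} Every leaf $p$ owns the following vertices.
\begin{itemize}
\item A bank.
\item The rows of $r$ tables $T_{p,0},\dots,T_{p,r-1}$. Let $x$ be the ancestor of $p$ at depth $d$, and suppose that $p$ lies in the subtree of the $j$th child of $x$. Then $T_{p,d}$ has format $(I_x,I'_x)$ and content $X_{x,j}$. Its width is $m2^d$.
\item A hub, adjacent to the bank vertices and rows of $p$ and to all other hubs.
\item The tests of a \emph{gadget $(p,p')$} for every leaf $p'$, including $p'=p$. This gadget is given by Lemma~\ref{lem:gadget} for the banks of $p$ and $p'$ and the $r$ tables of $p$. Its capacity is $w_d$, where $d$ is the depth of the lowest common ancestor of $p$ and $p'$. In particular, $d=r$ if $p'=p$. Each test appears in $M+1$ copies that have the same neighbors.
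\end{itemize}
This time the edges of the gadgets are edges of $G$. By Lemma~\ref{lem:gadget}(a), every vertex is within distance $2$ of a hub. So the diameter is at most $5$.

\begin{lemma}\label{lem:yes}
If all instances are yes-instances, then $\opt\le Y$.
\end{lemma}
\begin{proof}
The instances use disjoint positions, so their common elements combine into one label $J$. This label passes every table. For each leaf, select its hub, the $\ell$ vertices that spell $J$ in its bank, and the row of $J$ in each of its $r$ tables. These are $Y$ vertices. The hubs dominate the banks and rows, and the tests are dominated by Lemma~\ref{lem:gadget}(b).
\end{proof}

\begin{lemma}\label{lem:no}
If all instances are no-instances, then $\opt>\alpha Y$.
\end{lemma}
\begin{proof}
Suppose that $S$ is a dominating set with $|S|\le\alpha Y\le M$. Every test has a copy outside $S$, so every test has a neighbor in $S$. Let $\mathcal J(p)$ be the set of labels that $S$ spells in the bank of $p$. Call the leaf $p$ \emph{light} if $|\mathcal J(p)|\le r$. The bank of any other leaf contains at least $\Lambda$ vertices of $S$. By~\eqref{eq:ell}, more than an $r^2/k$ fraction of the leaves are light.

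\smallskip\noindent\emph{Step 1: choosing a light leaf.} We construct a path $x_0,\dots,x_r$ down from the root, such that more than an $r(r-d)/k$ fraction of the leaves in the subtree of $x_d$ are light. This holds for the root $x_0$.

Given $x=x_d$ with $d<r$, pick any light leaf $p_d$ in its subtree. Discard the $j$th child of $x$ if some $J\in\mathcal J(p_d)$ has $(J|_{I_x},J|_{I'_x})\in X_{x,j}$. The sets $X_{x,j}$ are pairwise disjoint and $|\mathcal J(p_d)|\le r$, so at most $r$ children are discarded. They account for at most an $r/k$ fraction of the leaves under $x$. Hence, under some remaining child, the fraction of light leaves exceeds $r(r-d-1)/k$. Let $x_{d+1}$ be that child.

The path ends at a light leaf $p=x_r$. Put $p_r=p$. By construction, gadget $(p,p_d)$ has capacity at least $w_d$ for every $d\le r$. Moreover, for $d<r$, every label in $\mathcal J(p_d)$ fails $T_{p,d}$.

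\smallskip\noindent\emph{Step 2: one inequality for each depth.} For $J\in\mathcal J(p)$, let $\rho(J)$ be the least $d$ for which $J$ fails $T_{p,d}$. Let $\rho(J)=r$ if $J$ passes all tables of $p$. We claim that
\begin{equation}\label{eq:rank}
\sum_{J\in\mathcal J(p):\ \rho(J)\le d}2^{\rho(J)}\ \ge\ 2^d\qquad\text{for all }0\le d\le r .
\end{equation}
Suppose that the sum is at most $2^d-1$ for some $d$. By Step 1, every $J\in\mathcal J(p)\cap\mathcal J(p_d)$ has $\rho(J)\le d$, and so appears in the sum. It follows that $\rho(J)<d\le r$, so $J$ fails the table $T_{p,\rho(J)}$, which has width $m2^{\rho(J)}$. Assign this table to $J$. The total width is at most $m(2^d-1)=w_d$. By Lemma~\ref{lem:gadget}(c), some test of gadget $(p,p_d)$ has no neighbor in $S$. This contradiction proves~\eqref{eq:rank}.

\smallskip\noindent\emph{Step 3: counting labels.} We pick distinct labels $J_0,\dots,J_r\in\mathcal J(p)$ with $\rho(J_d)\le d$, in this order. Once $J_0,\dots,J_{d-1}$ have been chosen, they contribute at most $\sum_{i<d}2^i=2^d-1$ to the sum in~\eqref{eq:rank}. So the sum contains another label, which we take as $J_d$. Hence $|\mathcal J(p)|\ge r+1$, although $p$ is light.
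\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lbG}]
The graph has $O(q^{w_r+1})$ vertices. As before, given a large $n$, we choose $q=\Omega(n^{1/(w_r+1)})$ and pad with pendant vertices at a hub. These are owned by the leaf of that hub, and they do not affect Lemmas~\ref{lem:yes} and~\ref{lem:no}.

It remains to give the partitions required by Definition~\ref{def:family}. Let $x$ be an inner node of depth $d$. Let $V_{x,j}$ consist of the vertices owned by leaves in the subtree of its $j$th child. Add the vertices of all leaves outside the subtree of $x$ to $V_{x,1}$. The input $X_{x,j}$ affects only edges between a test and a row owned by the same leaf, and that leaf is in the subtree of the $j$th child. These edges lie inside $V_{x,j}$.

An edge between different parts either joins two hubs, or joins a test of some gadget $(p,p')$ to the bank of $p'$. In the second case $p$ and $p'$ are in different parts, so their lowest common ancestor has depth at most $d$. Such a gadget has $O(q^{w_d+1})$ tests, each with at most $\ell q$ neighbors in the bank of $p'$. The number of gadgets is constant. Therefore
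\[
C_x=O(q^{w_d+2}),\qquad K_x=q^{w_r+m2^d},\qquad \frac{K_x}{C_x}=\Omega\bigl(q^{m2^r-2}\bigr).
\]
The last bound is the same at every depth. By Lemmas~\ref{lem:yes} and~\ref{lem:no}, we have an $\alpha$-gap family, and Lemma~\ref{lem:framework} gives
\[
R+1=\Omega\left(n^{\frac{m2^r-2}{m(2^r-1)+1}}\Big/\log n\right).
\]
As $m$ grows, the exponent tends to $2^r/(2^r-1)=1+1/(2^r-1)$. A sufficiently large constant $m$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds are Theorems~\ref{thm:ubP} and~\ref{thm:ubG} with $\eps=\alpha-r$. The lower bounds are Theorems~\ref{thm:lbP} and~\ref{thm:lbG}, which hold for every $\eta>0$.
\end{proof}

\end{document}
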